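\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ext}{{\textstyle\bigwedge}}

\begin{document}

\title{Detecting the Genus with Knot Polynomials of Braided Hopf Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garoufalidis and Kashaev attach knot polynomials to braided Hopf algebras with automorphisms, and expect them to bound the Seifert genus. We prove such a bound for every finite-dimensional graded braided Hopf algebra, and we show that for every knot it is attained. One explicit sequence of integral $R$-matrices suffices. Its polynomials detect the genus of all knots and, once extended to links, the Thurston norm of all non-split links. Leading coefficients in the same family detect fibredness.
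\end{abstract}

\maketitle

\section{Introduction}

\subsection{From genus bounds to genus detection}

Can the Seifert genus $g(K)$ of a knot be read off from the degree of a polynomial defined by an $R$-matrix? The Alexander polynomial $\Delta_K$ is defined in this way and bounds the genus from below, but it equals $1$ on knots of every genus. The invariants known to do better are of a different kind. Knot Floer homology detects the genus \cite{OS}, but it is a homology theory. Twisted Alexander polynomials detect it \cite{FV3}, but only after a representation of the knot group has been chosen to suit the knot.

The question is a main motivation for the polynomials that Garoufalidis and Kashaev \cite{GK} construct from braided Hopf algebras with automorphisms. Their first examples $V_1$, $\Lambda_1$ and $\Lambda_{-1}$ were extended to links by Garoufalidis, Harper, Kohli, Song and Tahar \cite{GHKST}, who also proved that $\Lambda_1(t_0,t_1)=\Delta(t_0)\Delta(t_1)$. The polynomials $V_n$ have since been identified with the colored Links--Gould polynomials \cite{GHKKW,JLiu}, which bound the genus \cite{KT,GHKKW}. For $V_2$, the bound is an equality on all prime knots with at most $19$ crossings \cite{GL}. Bounds are also known for twisted Drinfeld doubles and unrolled quantum groups \cite{LNV1,LNV2} and for Lie superalgebras \cite{GLN}, and equality is known in special cases, such as the ADO invariants of fibred links \cite{LNV3}. L\'opez Neumann and van der Veen ask in \cite{LNV1} whether Hopf-algebraic techniques can actually detect the genus. As far as we know, no family of $R$-matrices has been proved to attain its degree bound on all knots.

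We exhibit such a family within the construction of \cite{GK}. The input of that construction is a finite-dimensional graded braided Hopf algebra $H=H_0\oplus\dots\oplus H_d$ over a field $\KK$, with $H_d\neq0$, and a degree-preserving automorphism $\psi$. We call $d=d(H)$ the top degree. The automorphism $\phi$ which equals $t^i\psi$ on $H_i$ determines a rigid $R$-matrix on $H$, hence an invariant $J_H(K)\in\End(H)[t^{\pm1}]$ of oriented knots. The unit and the counit $\epsilon$ turn it into a polynomial
\begin{equation}\label{eq.P}
P_{H,K}(t)=\epsilon\bigl(J_H(K)\,1\bigr)\in\KK[t^{\pm1}].
\end{equation}
For a Nichols algebra, this is the $(1,1)$-entry of $J_H(K)$. The degree of a Laurent polynomial will always mean its highest exponent minus its lowest exponent.

\subsection{Our results}

The first result confirms, for all finite-dimensional graded $H$, the expectation stated in the introduction of \cite{GK}. It needs no ribbon structure and no assumption on the type of the braiding.

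\begin{Theorem}\label{thm.bound}
For every $(H,\psi)$ of top degree $d$ and every knot $K$, the exponents of $t$ in $J_H(K)$ lie between $-d\,g(K)$ and $d\,g(K)$. In particular, $\deg P_{H,K}\le 2d\,g(K)$.
\end{Theorem}

For $m\ge1$, let $G_m$ be the group of signed permutation matrices acting on $U_m=\QQ^{m^2}$, and let $x_m\in G_m$ be a product of $m$ disjoint $m$-cycles. For $k\ge0$, consider the Hopf superalgebra
\[
H_{m,k}=\Ext\bigl(U_m^{\oplus k}\bigr)\rtimes\QQ[G_m],\qquad d(H_{m,k})=km^2,
\]
with $\psi$ the conjugation by $x_m$. Its $R$-matrix has entries in $\ZZ[t]$ and is written out in Lemma~\ref{lem.R}. We denote its polynomial by $P^{(k)}_{m,K}$, and we set $P_{m,K}=P^{(2)}_{m,K}$. The sequence begins with $P_{1,K}(t)=\Lambda_{1,K}(t,t)$. Our main result is the following.

\begin{Theorem}\label{thm.genus}
For every knot $K$, there is an integer $m_0\geq 1$ such that
\[
\deg P_{m,K}=4m^2\,g(K)
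\]
for all multiples $m$ of $m_0$. Consequently,
\[
g(K)=\max_{(H,\psi)}\ \frac{\deg P_{H,K}}{2\,d(H)},
\]
where $H$ runs over the finite-dimensional graded braided Hopf algebras with $d(H)>0$.
\end{Theorem}

In particular, the bound is sharp for $m=n!$ and all large $n$. The same family also recognizes fibred knots.

\begin{Theorem}\label{thm.fibred}
A knot $K$ is fibred if and only if, for every $m$, the polynomials $P^{(0)}_{m,K}$, $P^{(2)}_{m,K}$ and $P^{(4)}_{m,K}$ have the same leading coefficient.
\end{Theorem}

The last result concerns a link $L$ with exterior $X$. For $f\in\ZZ[H_1(X)]$ and $\xi\in H^1(X;\RR)$, let $\deg_\xi f$ be the length of the image under $\xi$ of the Newton polytope of $f$. Let $\|\xi\|$ be the Thurston norm.

\begin{Theorem}\label{thm.links}
The state sum for $P_m$ extends to non-split oriented links with $\ell\ge2$ components. It gives an invariant $P_{m,L}\in\ZZ[t_1^{\pm1},\dots,t_\ell^{\pm1}]$, defined up to a monomial, with
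\[
\deg_\xi P_{m,L}\le 2m^2\|\xi\|\qquad\text{for all }\xi\in H^1(X;\RR).
\]
For each $L$, there is an $m_0$ such that equality holds for all $\xi$ whenever $m_0$ divides $m$.
\end{Theorem}

We note the limits of these results. The algebra $H_{m,k}$ is a Nichols algebra extended by a finite group, and is not itself a Nichols algebra. We do not decide whether the polynomials $V_n$, or those of Nichols algebras alone, detect the genus. We give no estimate for $m_0$, and no finite set of the $P_m$ suffices for all knots; see Remark~\ref{rem.finite}.

\subsection{Plan of the proofs}

Section~\ref{sec.review} recalls the construction of \cite{GK} and the facts about twisted torsion that we use.

In Section~\ref{sec.bound}, we draw a Seifert surface with flat bands and show that the operator of a band crossing is regular at $t=0$ or at $t=\infty$, according to which side of the surface is visible. This gives Theorem~\ref{thm.bound}. Estimating degrees on a disc-and-band diagram is the method of \cite{LNV1,KT}.

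In Section~\ref{sec.identify}, we identify the polynomial of $\Ext U\rtimes\QQ[G]$ with a sum of twisted Alexander polynomials over homomorphisms to $G$. This generalizes the formula of \cite{GHKST} for $\Lambda_1(t,t)$. The two ingredients are known separately. Finite groups give $R$-matrices that count colorings \cite{Ei}, and exterior algebras give Alexander polynomials \cite{KS}, or twisted ones when a representation is fixed \cite{LN}.

Section~\ref{sec.detect} proves Theorems~\ref{thm.genus} and~\ref{thm.fibred}. Taking two copies of $U_m$ makes every term of the sum a square, so extreme terms cannot cancel. It then suffices to find one homomorphism to $G_m$, with meridian $x_m$, whose term has full degree. For this we adapt the argument of Friedl and Vidussi \cite{FV3}, which rests on the virtual fibering theorem. Links are treated in Section~\ref{sec.links}.

\section{Knot polynomials from braided Hopf algebras}\label{sec.review}

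\subsection{A review of the construction}

We work in a rigid braided category of finite-dimensional vector spaces. Tensor products, duals, evaluations and coevaluations are the usual ones, and only the braiding $\tau$ is new. Let $H$ be a Hopf algebra in this category, with product $\nabla$, coproduct $\Delta$ and invertible antipode $S$. The summands $H_i$ are objects of the category, $\psi$ is a morphism, and the structure maps preserve degrees.

With $\phi$ as in the introduction, put
\begin{align}
\delta&=(\nabla\otimes\id)(\id\otimes\tau)(\id\otimes\id\otimes S\phi)(\Delta\otimes\id)\Delta,\label{eq.delta}\\
R&=(\nabla\otimes\id)(\id\otimes\tau)(\delta\otimes\phi).\label{eq.R}
\end{align}
By \cite[Theorems 3.5 and 3.6]{GK}, applied over $\KK(t)$, the map $\delta$ is a left coaction of $H$ on itself and $R$ is a rigid $R$-matrix. Rigidity says that the partial transposes of $R^{\pm1}$ are invertible. Equivalently, the two maps
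\begin{equation}\label{eq.rigid}
\End(H)\to\End(H),\qquad h\mapsto\tr_2\bigl((\id\otimes h)R^{\pm1}\bigr)
\end{equation}
are bijective, where $\tr_2$ is the partial trace over the second factor.

\subsection{Diagrams with rotation}

A rigid $R$-matrix is the self-braiding of an object $Y_0$ of a rigid braided category of vector spaces; see \cite{Ta}. Let $Y_k$, $k\in\ZZ$, be its iterated duals, with evaluations $\ev\colon Y_{k+1}\otimes Y_k\to\KK(t)$. Let $R_{k,l}\colon Y_k\otimes Y_l\to Y_l\otimes Y_k$ be the braiding, in which $Y_k$ is the over-strand. Then $R_{0,0}=R$, and caps slide over and under strands:
\begin{equation}\label{eq.slide}
\begin{aligned}
(\id\otimes\ev)(R_{k+1,l}\otimes\id)(\id\otimes R_{k,l})&=\ev\otimes\id,\\
(\ev\otimes\id)(\id\otimes R_{k,l})(R_{k,l+1}\otimes\id)&=\id\otimes\ev.
\end{aligned}
\end{equation}
Each equation says that one of its two braidings is inverse to a partial transpose of the other. So $R$ and \eqref{eq.slide} determine all the $R_{k,l}$.

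A generic diagram of a long knot is labelled by starting with $Y_0$ and changing the index by $\pm1$ at each cup and cap, according to the direction of turning. Upward strands receive even indices and downward strands odd ones. The resulting linear map is invariant under regular isotopy \cite{FY}, so it depends only on the knot, the writhe and the rotation number \cite{Tr}. The invariant of \cite{GK} is this map for a diagram of writhe zero whose cups and caps all point to the left. Such a diagram has rotation number zero. Therefore:
\begin{itemize}
\item[$(*)$] $J_H(K)$ is the value of any diagram of the long knot $K$ with writhe zero and rotation number zero.
\end{itemize}

\subsection{Twisted torsion}\label{sub.torsion}

Let $L$ be a non-split link with $\ell$ components, exterior $X$ and group $\pi$. Present $L$ as the closure of a braid $\beta\in B_n$ whose first strand lies on the first component. Label the bottom ends by $y_1,\dots,y_n$, let a positive crossing change the labels $(y,y')$ to $(yy'y^{-1},y)$, and call the top labels $\beta(y_i)$. Then
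\[
\pi=\langle y_1,\dots,y_n\mid y_i=\beta(y_i),\ 2\le i\le n\rangle.
\]
Given a representation $\rho$ of $\pi$ of dimension $d$, send each meridian $y$ of the $j$-th component to $t_j\rho(y)$. Let $F_\rho$ be the image of the Fox matrix $(\partial\beta(y_i)/\partial y_j)_{i,j\ge2}$, and put
\begin{equation}\label{eq.wada}
\mathcal T_\rho=\frac{\det(1-F_\rho)}{\det(1-t_1\rho(y_1))}.
\end{equation}
This is Wada's formula \cite{Wa} for the twisted Reidemeister torsion of $X$. We use the following facts, in which $\rho$ is defined over $\QQ$ and has finite image. A general reference is \cite{FV1}.

\begin{itemize}
\item[$(T_1)$] A change of braid multiplies $\mathcal T_\rho$ by a sign and by the $d$-th power of a monomial that does not depend on $\rho$. The torsion of an induced representation is the torsion of the corresponding finite cover.
\item[$(T_2)$] If $L$ is a fibred knot of genus $g$ and $\rho$ is defined over $\ZZ$, then $\det(1-F_\rho)$ has degree $2dg$ and extreme coefficients $\pm1$ \cite{Cha,GKM}.
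\item[$(T_3)$] If $L$ is a non-fibred knot, then $\mathcal T_\rho=0$ for the regular representation $\rho$ of some finite quotient of $\pi$ \cite[Theorem 1.1]{FV2}.
\item[$(T_4)$] If $\ell\ge2$, then $\mathcal T_\rho$ is a Laurent polynomial. When it is nonzero, $\deg_\xi\mathcal T_\rho\le d\|\xi\|$ for all $\xi$ \cite{FK}, and its Newton polytope is symmetric about a point that depends only on $\beta$ and $d$ \cite{FKK}.
\end{itemize}

For a nonzero integral class $\xi$, we write $\mathcal T_{\rho,\xi}(t)$ for the torsion of the representation $y\mapsto t^{\xi(y)}\rho(y)$. It is obtained from $\mathcal T_\rho$ by the corresponding substitution. The degree of a rational function is that of its numerator minus that of its denominator.

\section{Bounding the degree}\label{sec.bound}

The inverse of $R$ and its partial transposes contain powers of $t$ of both signs. The next lemma confines the unwanted ones to a single factor on the under-strand, which can be put on either side of the crossing.

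Let $\phi_l$ be the automorphism of $Y_l$ determined by $\phi_0=\phi$ and $\ev(\phi_{l+1}\otimes\phi_l)=\ev$. For even $l$, its entries involve only the powers $t^0,\dots,t^d$, and those of its inverse only $t^{-d},\dots,t^0$.

\begin{Lemma}\label{lem.factor}
There are matrices $A_{k,l}$, invertible over $\KK[t]$, and $A'_{k,l}$, invertible over $\KK[t^{-1}]$, such that
\begin{alignat*}{3}
R_{k,l}&=A_{k,l}(\id\otimes\phi_l)&&=(\phi_l\otimes\id)A'_{k,l}&&\qquad\text{for $k$ even},\\
R_{k,l}&=(\phi_l^{-1}\otimes\id)A_{k,l}&&=A'_{k,l}(\id\otimes\phi_l^{-1})&&\qquad\text{for $k$ odd}.
\end{alignat*}
\end{Lemma}

\begin{proof}
For a left $H$-comodule $(N,\delta_N)$ and a left $H$-module $(M,\lambda_M)$, consider
\[
c_{N,M}=(\lambda_M\otimes\id)(\id\otimes\tau)(\delta_N\otimes\id)\colon N\otimes M\to M\otimes N.
\]
This is the formula for the Yetter--Drinfeld braiding \cite{Be}. The following properties of it use no compatibility between actions and coactions. It is natural in $N$ and in $M$, it has an inverse built from the same maps together with $S^{-1}$ and $\tau^{-1}$, and
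\[
c_{N\otimes N',M}=(c_{N,M}\otimes\id)(\id\otimes c_{N',M}),\qquad
c_{N,M\otimes M'}=(\id\otimes c_{N,M'})(c_{N,M}\otimes\id).
\]
Since $S$ is invertible, modules and comodules have left and right duals, whose structure maps are built from the original ones, $S^{\pm1}$ and $\tau^{\pm1}$. The evaluations are morphisms of modules, respectively comodules.

Take $M=H$ with action $\nabla$ and $N=H$ with coaction \eqref{eq.delta}. The action does not depend on $t$, and the coaction is polynomial in $t$. Thus all the iterated duals $M_l$ and $N_k$ are defined over $\KK[t]$, and $A_{k,l}=c_{N_k,M_l}$ is invertible over $\KK[t]$. By the properties above, the $A_{k,l}$ satisfy \eqref{eq.slide}.

Now insert the factors $\phi_l^{\pm1}$ as in the statement. In the first equation of \eqref{eq.slide}, the two factors are adjacent and cancel when $k$ is odd. When $k$ is even, they lie at the two ends of the under-strand and cancel after the cap has slid off. In the second equation, they cancel because $\ev(\phi_{l+1}\otimes\phi_l)=\ev$. So the modified operators also satisfy \eqref{eq.slide}. For $k=l=0$ we get $R$, by \eqref{eq.R}. Hence the modified operators are the $R_{k,l}$.

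For the second factorization, let $N'$ be $H$ with the coaction
\[
(\phi^{-1}\otimes\id)\delta=(\nabla\otimes\id)(\id\otimes\tau)(\phi^{-1}\otimes\id\otimes S)(\Delta\otimes\id)\Delta,
\]
which is polynomial in $t^{-1}$. Since $\phi$ is an algebra automorphism, $R=(\phi\otimes\id)c_{N',M}$. The same argument applies with $A'_{k,l}=c_{N'_k,M_l}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.bound}]
Put $g=g(K)$, and draw the long knot as the boundary of a half-plane with $2g$ bands attached. After replacing full twists of the bands by loops, the bands lie flat. The crossings then come in groups of four, where one band passes over another, and we arrange both bands to be transverse to the horizontal direction there.

Each group contains two positive and two negative crossings, so the writhe is zero. Each band lowers the Euler characteristic by one, so the rotation number is $\pm2g$ by the Gauss--Bonnet formula. Cancel it by adding $g$ positive and $g$ negative curls at the outgoing end, all turning in the same direction and each drawn with an upward crossing. By $(*)$, this diagram computes $J_H(K)$. Its cups and caps do not depend on $t$.

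Suppose that the surface lies to the right of its oriented boundary. A band is then labelled $Y_k\otimes Y_{k'}$ with $k$ even and $k'$ odd. It passes over a strand $Y_l$ by the operator
\[
(R_{k,l}\otimes\id)(\id\otimes R_{k',l})=(A_{k,l}\otimes\id)(\id\otimes A_{k',l})
\]
or by its inverse, and both have entries in $\KK[t]$. The crossing in a curl is $R_{k,l}^{\pm1}$ with $k$ and $l$ even. By Lemma~\ref{lem.factor}, its entries lie in $\KK[t]$ for a positive curl and in $t^{-d}\KK[t]$ for a negative one. Hence $J_H(K)$ has entries in $t^{-dg}\KK[t]$.

Now turn the picture over about the vertical axis, so that the surface lies to the left of its boundary. A band is labelled $Y_k\otimes Y_{k'}$ with $k$ odd and $k'$ even, and the displayed operator becomes $(A'_{k,l}\otimes\id)(\id\otimes A'_{k',l})$. This is invertible over $\KK[t^{-1}]$. A positive curl has entries in $t^d\KK[t^{-1}]$, and a negative curl in $\KK[t^{-1}]$. Hence $J_H(K)$ also has entries in $t^{dg}\KK[t^{-1}]$.
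\end{proof}

\section{Identifying the polynomial of a supergroup algebra}\label{sec.identify}

Fix a finite group $G$, an element $x\in G$ and a representation $U$ of $G$ of dimension $d$ over $\QQ$. In this section $H=\Ext U\rtimes\QQ[G]$, regarded as a Hopf algebra in super vector spaces. The elements of $U$ are odd and primitive of degree $1$, and those of $G$ are group-like of degree $0$. The automorphism $\psi$ is conjugation by $x$.

\subsection{The $R$-matrix}

The space $H^{\otimes n}$ is a direct sum of copies of $(\Ext U)^{\otimes n}=\Ext(U^{\oplus n})$ indexed by $G^n$. For $a\in G$ and an invertible operator $T$ on $U$, we write
\[
\bar a=axa^{-1},\qquad B(T)=\begin{pmatrix}1-T&T\\1&0\end{pmatrix}\in\End(U\oplus U).
\]

\begin{Lemma}\label{lem.R}
The $R$-matrix \eqref{eq.R} sends the summand $(a,b)$ to the summand $(\bar abx^{-1},a)$ by the map $\Ext B(t\bar a)$.
\end{Lemma}

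\begin{proof}
Let $u,v\in\Ext U$. In Sweedler notation, with the Koszul signs coming from $\tau$,
\begin{align*}
R(ua\otimes vb)&=\sum\pm\,u_{(1)}a\,\phi\bigl(a^{-1}S(u_{(3)})\,vb\bigr)\otimes u_{(2)}a\\
&=\sum\pm\,u_{(1)}\,\Ext(t\bar a)\bigl(S(u_{(3)})\,v\bigr)\,\bar abx^{-1}\otimes u_{(2)}a.
\end{align*}
The algebra $\Ext U$ is supercommutative, so its product, coproduct and antipode are homomorphisms of superalgebras. The map induced on $\Ext(U\oplus U)$ is therefore an algebra homomorphism. On generators it sends $(u,0)$ to $(u-t\bar au,u)$ and $(0,v)$ to $(t\bar av,0)$.
\end{proof}

Let $\varpi\in\End(H)$ be the parity operator, and put $D=\det(tx|_U)$.

\begin{Lemma}\label{lem.trace}
We have $\tr_2((\id\otimes\varpi)R)=\id$ and $\tr_2((\id\otimes\varpi)R^{-1})=D^{-1}\id$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem.R}, the only summands whose second index is preserved by $R$ or $R^{-1}$ are the $(a,a)$, and these are mapped to themselves. Put $T=t\bar a$, so that
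\[
B(T)^{-1}=\begin{pmatrix}0&1\\T^{-1}&1-T^{-1}\end{pmatrix}.
\]
The expressions to be computed are partial supertraces, which are multiplicative under tensor products of super vector spaces. Since $T$ is diagonalizable over $\CC(t)$, we may assume that $T$ is a scalar and $d=1$. For a scalar matrix $B=\left(\begin{smallmatrix}p&q\\r&s\end{smallmatrix}\right)$, the partial supertrace of $\Ext B$ is $1-s$ in degree $0$ and $p(1-s)+qr$ in degree $1$. Both numbers equal $1$ for $B(T)$, and both equal $T^{-1}$ for $B(T)^{-1}$.
\end{proof}

Thus $(D^{-1/2}R,D^{1/2}\varpi)$ is normalized in the same way as the enhanced $R$-matrices of \cite{GHKST}.

\subsection{Closed braids}

Let $K$ be the closure of $\beta\in B_n$, with writhe $w$. Since $K$ is a knot, $e=(n-1-w)/2$ is an integer. After stabilizing $\beta$, we may assume that $0\le e\le n-1$. Let $R(\beta)$ be the operator on $H^{\otimes n}$ defined by $\beta$.

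\begin{Lemma}\label{lem.braid}
We have $J_H(K)=D^{e}\,\tr_{2,\dots,n}\bigl((\id\otimes\varpi^{\otimes(n-1)})R(\beta)\bigr)$.
\end{Lemma}

\begin{proof}
Close the strands $2,\dots,n$ on the right. The cups point to the left and the caps to the right. Replace each cap by a crossing followed by a cap pointing to the left. The value of this piece is a pairing $v\otimes f\mapsto f(h_\pm v)$, where $\pm$ is the sign of the new crossing and $h_\pm\in\End(H)$.

Closing one crossing of the opposite sign with this piece gives a diagram of the trivial long knot with writhe and rotation number zero. So $\tr_2((\id\otimes h_\pm)R^{\mp1})=\id$. By Lemma~\ref{lem.trace} and the injectivity of \eqref{eq.rigid}, we get $h_-=\varpi$ and $h_+=D\varpi$.

For $\beta$, choose $e$ of the $n-1$ new crossings to be positive and the others negative. The writhe becomes $w+e-(n-1-e)=0$, and $(*)$ gives the formula.
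\end{proof}

For a homomorphism $\rho\colon\pi\to G$ with $\rho(y_1)=x$, regarded as a representation on $U$, put
\begin{equation}\label{eq.Delta}
\Delta_\rho(t)=D^{e}\det(1-F_\rho)=D^e\det(1-tx)\,\mathcal T_\rho(t).
\end{equation}

\begin{Lemma}\label{lem.sum}
We have $P_{H,K}=\sum_\rho\Delta_\rho$, summed over all $\rho\colon\pi\to G$ with $\rho(y_1)=x$.
\end{Lemma}

\begin{proof}
Insert Lemma~\ref{lem.braid} into \eqref{eq.P}, and consider first the indices in $G$. The summands that contribute correspond to labellings of the arcs of the long knot by elements of $G$ with two properties. The incoming arc is labelled $1$, and passing under an arc labelled $a$ at a crossing of sign $\pm$ changes a label $b$ to $\bar a^{\pm1}bx^{\mp1}$. The counit puts no condition on the outgoing label.

At such a crossing, $\bar b$ changes to $\bar a^{\pm1}\bar b\,\bar a^{\mp1}$. So the elements $\bar a$ satisfy the Wirtinger relations and define a homomorphism $\rho$ with $\rho(y_1)=x$. Conversely, $\rho$ determines the labels one after another along the knot, and by induction the label $a$ of each arc has $\bar a$ equal to the image of its meridian. Hence labellings and homomorphisms are in bijection.

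Fix $\rho$. On the corresponding summand, $R(\beta)$ acts by $\Ext B_\rho$, where $B_\rho\in\End(U^{\oplus n})$ is the product of the matrices $B(T)^{\pm1}$ of the crossings. Let $B'_\rho$ be obtained by deleting the first block row and column. The first tensor factor enters and leaves in degree $0$, so $\rho$ contributes
\[
D^e\sum_i(-1)^i\tr\bigl(\Ext^iB'_\rho\bigr)=D^e\det(1-B'_\rho).
\]

It remains to compare $B'_\rho$ with $F_\rho$. At a positive crossing, let $T$ and $T'$ be the images of the incoming meridians, including the factor $t$, and put $T''=TT'T^{-1}$. Then
\begin{equation}\label{eq.gauge}
\begin{pmatrix}1-T''&T\\1&0\end{pmatrix}
\begin{pmatrix}1-T&0\\0&1-T'\end{pmatrix}
=\begin{pmatrix}1-T''&0\\0&1-T\end{pmatrix}B(T).
\end{equation}
The first matrix is the Fox matrix of the crossing, and the diagonal matrices are invertible over $\QQ(t)$. By the chain rule, $F_\rho$ is conjugate to $B'_\rho$ by the block diagonal matrix with blocks $1-t\rho(y_i)$, $i\ge2$.
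\end{proof}

Replacing $U$ by $U^{\oplus k}$ raises \eqref{eq.Delta} to the $k$-th power. For the algebras of the introduction, we obtain
\begin{equation}\label{eq.Pmk}
P^{(k)}_{m,K}(t)=\sum_{\substack{\rho\colon\pi\to G_m\\ \rho(y_1)=x_m}}\Delta_\rho(t)^k,
\end{equation}
where $\Delta_\rho\in\ZZ[t^{\pm1}]$ is computed in $U_m$. For $k=0$, this is the number of homomorphisms in the sum.

\section{Detecting the genus and fibredness}\label{sec.detect}

\subsection{Signed permutation representations}

Friedl and Vidussi \cite{FV3} show that the Thurston norm is detected by some representation with finite image; see also \cite{FN}. We need one by signed permutation matrices. Ordinary permutation representations do not suffice, since they contain the trivial representation. We therefore repeat their argument, with a character of $2$-power order.

\begin{Lemma}\label{lem.cert}
Let $X$ be the exterior of a non-split link other than the unknot, and let $\xi_1,\dots,\xi_r\in H^1(X;\ZZ)$ be nonzero. There is a representation $\rho$ of $\pi$ by signed permutation matrices, of some size $N$, such that $\mathcal T_{\rho,\xi_i}$ is nonzero of degree $N\|\xi_i\|$ for every $i$.
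\end{Lemma}

\begin{proof}
The manifold $X$ is irreducible with non-empty toroidal boundary. By the work of Agol, Liu, Przytycki and Wise, its group is virtually RFRS; see \cite{AFW}. By \cite[Theorem 5.1]{Ag}, each $\xi_i$ pulls back to a limit of fibred classes in some finite cover. This property passes to further covers, so one cover $\widetilde X$, of degree $n$, serves for all $i$. Denote the pull-backs by $\tilde\xi_i$. Then $\|\tilde\xi_i\|=n\|\xi_i\|$ by \cite[Corollary 6.13]{Ga}.

If $b_1(\widetilde X)=1$, the link is a knot and $\tilde\xi_i$ is itself fibred. The knot is then fibred by Stallings' theorem, and the trivial representation works by $(T_2)$.

Assume that $b_1(\widetilde X)\ge2$, and let $A$ be $H_1(\widetilde X)$ modulo torsion. The abelian torsion of $\widetilde X$ is its Alexander polynomial $f\in\ZZ[A]$ \cite{Tu}. By \cite[Theorem 1.1]{Mc}, we have $\deg_\eta f=\|\eta\|$ for fibred classes $\eta$, and so by continuity for $\eta=\tilde\xi_i$. Let $f_i^+$ and $f_i^-$ be the sums of those terms of $f$ on which $\tilde\xi_i$ is largest and smallest.

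Characters of $2$-power order are Zariski dense in $\mathrm{Hom}(A,\CC^*)$. So there is a character $\chi\colon A\to\langle\zeta\rangle$, with $\zeta$ a primitive $2^s$-th root of unity and $s\ge1$, which vanishes on none of the $f_i^\pm$. Its Galois conjugates have the same property. For each of them, the torsion of $\widetilde X$ twisted by that character and by $t^{\tilde\xi_i}$ is the image of $f$, and has degree $n\|\xi_i\|$.

Through $\chi$, the group $A$ acts on $\QQ(\zeta)$ by signed permutations of the basis $1,\zeta,\dots,\zeta^{2^{s-1}-1}$. Over $\CC$, this representation is the sum of the $2^{s-1}$ Galois conjugates of $\chi$. Let $\rho$ be the representation of $\pi$ induced from it. It consists of signed permutation matrices of size $N=2^{s-1}n$, and $(T_1)$ gives the required degrees.
\end{proof}

The next lemma moves the meridians into the conjugacy class of $x_m$. This is what allows the $R$-matrices to be chosen independently of the link.

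\begin{Lemma}\label{lem.merid}
Let $\rho$ be a representation of $\pi$ by signed permutation matrices of size $N$. Let $m$ be a multiple of $N$ and of the orders of the images of the meridians. Then there is a homomorphism $\rho'\colon\pi\to G_m$ which sends $y_1$ to $x_m$, sends every meridian to a conjugate of $x_m$, and satisfies
\[
\mathcal T_{\rho'}(t_1,\dots,t_\ell)=\prod_{\omega^m=1}\mathcal T_\rho(\omega t_1,\dots,\omega t_\ell)^{m/N}.
\]
\end{Lemma}

\begin{proof}
After replacing $\rho$ by the sum of $m/N$ copies, we may assume that $N=m$. Let $z$ be the cyclic permutation of a basis $(e_i)_{i\in\ZZ/m}$, and identify $x_m$ with $1\otimes z$. Define $\rho'(y)=\rho(y)\otimes z$ on meridians. If $a$ is a signed permutation matrix with $a^m=1$, then the signed permutation $v\otimes e_i\mapsto a^iv\otimes e_i$ conjugates $1\otimes z$ to $a\otimes z$. So every meridian is sent to a conjugate of $x_m$, and after a conjugation $\rho'(y_1)=x_m$. The formula follows from \eqref{eq.wada} by diagonalizing $z$.
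\end{proof}

\subsection{Absence of cancellation}

\begin{Lemma}\label{lem.squares}
Let $f_1,\dots,f_r$ be real Laurent polynomials in any number of variables, not all zero. The Newton polytope of $\sum f_i^2$ is twice the convex hull of the Newton polytopes of the $f_i$.
\end{Lemma}

\begin{proof}
One inclusion is clear. If $v$ is a vertex of the convex hull, then $2v=v+v$ is the only way to write $2v$ as a sum of two of its points. So the coefficient of $t^{2v}$ in $\sum f_i^2$ is the sum of the squares of the coefficients of $t^v$ in the $f_i$, which is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.genus}]
For the unknot, $P_{m,K}=1$. Suppose that $g=g(K)\geq1$, so that a generator of $H^1(X;\ZZ)$ has norm $2g-1$. Choose $\rho$ by Lemma~\ref{lem.cert}, and let $m_0$ be a common multiple of its size and of the order of $\rho(y_1)$.

If $m_0$ divides $m$, Lemma~\ref{lem.merid} gives a term $\rho'$ of \eqref{eq.Pmk} with $\deg\mathcal T_{\rho'}=m^2(2g-1)$. By \eqref{eq.Delta}, $\deg\Delta_{\rho'}=2m^2g$. Lemma~\ref{lem.squares} now gives $\deg P_{m,K}\ge4m^2g$. The opposite inequality is Theorem~\ref{thm.bound} with $d=2m^2$. The formula for $g(K)$ follows from this equality and Theorem~\ref{thm.bound}.
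\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.fibred}]
The sum \eqref{eq.Pmk} contains the abelian homomorphism, for which $\Delta_\rho=\det\Delta_K(tx_m)\neq0$. Let $E$ be the set of those $\rho$ for which $\Delta_\rho$ is nonzero and has the greatest top exponent. For $\rho\in E$, let $a_\rho\in\ZZ\setminus\{0\}$ be the leading coefficient of $\Delta_\rho$. The three leading coefficients in the statement are
\[
\#\{\rho\},\qquad\sum_{\rho\in E}a_\rho^2,\qquad\sum_{\rho\in E}a_\rho^4 .
\]
The last two agree exactly when every $a_\rho$ is $\pm1$. So all three agree exactly when, in addition, $E$ contains every $\rho$.

Let $K$ be fibred of genus $g$. By Theorem~\ref{thm.bound} and Lemma~\ref{lem.squares}, the exponents of each $\Delta_\rho$ lie in $[-m^2g,m^2g]$. By $(T_2)$, each $\Delta_\rho$ has degree $2m^2g$ and leading coefficient $\pm1$. So each has top exponent $m^2g$, and the three numbers agree.

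If $K$ is not fibred, then $(T_3)$ and Lemma~\ref{lem.merid} give an $m$ and a term with $\Delta_{\rho'}=0$. This term is not in $E$.
\end{proof}

\begin{Remark}\label{rem.finite}
No finite set of the $P_m$ detects even the unknot. Choose coprime integers $p,q>1$ that are prime to the orders of the groups $G_m$ in question. Every homomorphism from the torus knot group $\langle u,v\mid u^p=v^q\rangle$ to one of these groups has cyclic image. Let $K$ be an untwisted Whitehead double of this torus knot. Every homomorphism from its group to $G_m$ then factors through the group of the double of the unknot, which is $\ZZ$. Only the abelian term remains in \eqref{eq.Pmk}, and $\Delta_K=1$ gives $P_{m,K}=1$.
\end{Remark}

\section{Extending $P_m$ to links}\label{sec.links}

On a closed component, the labels used in Lemma~\ref{lem.sum} wo uld impose a condition on the longitude. To avoid it, we keep only $\bar a$ in place of $a$. Let $C\subset G_m$ be the conjugacy class of $x_m$, and put
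\[
U=U_m^{\oplus2},\qquad V=\Ext U\otimes\QQ[C].
\]
By Lemma~\ref{lem.R}, the $R$-matrix of $H_{m,2}$ descends along $ua\mapsto u\otimes\bar a$ to an $R$-matrix $R_t$ on $V$. It sends the summand $(c,c')$ to the summand $(cc'c^{-1},c)$ by $\Ext B(tc)$.

Let $L$ be the closure of $\beta\in B_n$, with $\ell\ge2$ components. Define $R(\beta)\in\End(V^{\otimes n})$ by placing $R_{t_j}^{\pm1}$ at each crossing whose over-strand lies on the $j$-th component. As in \cite{GHKST}, we leave the first strand open and form
\[
\tr_{2,\dots,n}\bigl((\id\otimes\varpi^{\otimes(n-1)})R(\beta)\bigr)\in\End(V).
\]
Let $\langle\beta\rangle$ be the diagonal entry of this operator at $1\otimes x_m$, and set
\[
P_{m,L}=\frac{\langle\beta\rangle}{\det(1-t_1x_m|_U)}.
\]
For a knot, $\langle\beta\rangle$ is $P_{m,K}$ up to a power of $t$. For links, the division makes the result independent of the open component, as it does for the multivariable Alexander polynomial.

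\begin{Lemma}\label{lem.linksum}
We have
\begin{equation}\label{eq.linksum}
P_{m,L}=\frac1{|C|}\sum_\rho\mathcal T_\rho^{\,2},
\end{equation}
summed over the homomorphisms $\rho\colon\pi\to G_m$ that send all meridians into $C$, with the torsion computed in $U_m$. In particular, $P_{m,L}$ is an integral Laurent polynomial which, up to a monomial, depends only on $L$.
\end{Lemma}

\begin{proof}
The summands contributing to $\langle\beta\rangle$ are the tuples $(x_m,c_2,\dots,c_n)\in C^n$ fixed by $\beta$. These are the homomorphisms of the statement with $\rho(y_1)=x_m$. The computation in Lemma~\ref{lem.sum} applies with the variables $t_j$, since \eqref{eq.gauge} holds for arbitrary $T$ and $T'$. So each such $\rho$ contributes $\det(1-F_\rho)^2$ to $\langle\beta\rangle$, and $\mathcal T_\rho^2$ to $P_{m,L}$. Torsion is invariant under conjugation, which gives \eqref{eq.linksum}.

By $(T_4)$, $P_{m,L}$ is a Laurent polynomial. It is integral because $\langle\beta\rangle$ is integral and the denominator is monic in $t_1$. By $(T_1)$, a change of braid multiplies all terms of \eqref{eq.linksum} by the same monomial.
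\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.links}]
We use the convention $\deg_\xi0=0$. By $(T_4)$, the Newton polytopes of the nonzero terms of \eqref{eq.linksum} have a common center of symmetry. Hence, by Lemma~\ref{lem.squares} and $(T_4)$,
\begin{equation}\label{eq.max}
\deg_\xi P_{m,L}=2\max_\rho\deg_\xi\mathcal T_\rho\le2m^2\|\xi\|.
\end{equation}

The space $H^1(X;\RR)$ is covered by finitely many rational cones of full dimension on which the Thurston norm is linear. Choose a nonzero integral class $\xi_i$ in the interior of each, and take $\rho$ of size $N$ from Lemma~\ref{lem.cert}. Specialization cannot increase a degree, so $\deg_{\xi_i}\mathcal T_\rho\ge N\|\xi_i\|$. On each cone, the function $\deg_\xi\mathcal T_\rho-N\|\xi\|$ is thus convex, non-positive, and zero at an interior point. It therefore vanishes identically.

Let $m_0$ be a common multiple of $N$ and of the orders of the images of the meridians. If $m_0$ divides $m$, Lemma~\ref{lem.merid} gives a term $\rho'$ of \eqref{eq.linksum} with $\deg_\xi\mathcal T_{\rho'}=m^2\|\xi\|$ for all $\xi$. So \eqref{eq.max} is an equality.
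\end{proof}

\appendix

\section{Explicit examples}

\subsection{The trivial group}
For $G=1$ and $U=\QQ u$, in the basis $(1\otimes1,\,1\otimes u,\,u\otimes1,\,u\otimes u)$, Lemma~\ref{lem.R} gives
\[
R=\begin{pmatrix}1&0&0&0\\0&0&1&0\\0&t&1-t&0\\0&0&0&-t\end{pmatrix}.
\]
The pair $(t^{-1/2}R,t^{1/2}\varpi)$ is the enhanced Alexander $R$-matrix of \cite[Section 2.4]{GHKST}. So the normalization \eqref{eq.Delta} yields the symmetric Alexander polynomial. For general $G$, diagonalizing $x$ shows that the abelian homomorphism contributes $\det\Delta_K(tx)$. For $m=1$ this is the only term, and $P_{1,K}=\Delta_K^2$.

\subsection{The symmetric group $S_3$}
Let $G=S_3$, let $x$ be a transposition, and let $U$ be the two-dimensional irreducible representation, so that $D=-t^2$. For the trefoil, take $\beta=\sigma_1^3$, so that $e=-1$; the formula \eqref{eq.Delta} is unchanged by stabilization, by Lemma~\ref{lem.trace}. Here $1-B'_\rho=1-tx+t^2cx$, where $c$ is the image of the meridian of the second over-strand. Its determinant is $1+t^2+t^4$ for $c=x$, and $(1-t^2)^2$ for each of the other two transpositions. Hence
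\[
P_{H,3_1}=-t^{-2}\bigl(1+t^2+t^4+2(1-t^2)^2\bigr)=-3\,(t^2-1+t^{-2}).
\]

\end{document}
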